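\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\renewcommand{\H}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{quest}[theorem]{Question}

\title[Hyperbolic manifolds with vanishing first Betti number]{One-sided totally geodesic hypersurfaces and hyperbolic $n$-manifolds with vanishing first Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}

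\begin{document}

\begin{abstract}
For every $n\geq 4$ we construct closed orientable hyperbolic $n$-manifolds of arbitrarily large injectivity radius in which all totally geodesic hypersurfaces are one-sided. Using a theorem of Bergeron, Millson and Moeglin, we deduce that these manifolds have first Betti number zero and are projectively rigid.
\end{abstract}

\keywords{arithmetic manifold, totally geodesic submanifold, first Betti number, projective rigidity}

\maketitle

\section{Introduction}
\label{intro}

An old question about hyperbolic manifolds, raised by Cooper in dimension $3$ (see \cite[Problem 3.58]{Kir}), is the following: {\em Must a closed hyperbolic $n$-manifold of sufficiently large injectivity radius have positive first Betti number?} For $n=3$ the answer is no. This was shown by Calegari and Dunfield \cite{CD} assuming conjectures in number theory, and then unconditionally by Boston and Ellenberg \cite{BE}. The answer is also no for $n=7$, since Bergeron and Clozel \cite{BC} proved that $b_1=0$ for the congruence manifolds arising from triality, a construction special to that dimension. In this paper we show that the answer is no for every $n\geq 4$.

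In dimension $4$ the homology of particular manifolds tiled by right-angled polytopes has been computed (see \cite{RT} and \cite{MZ}), and $b_1=0$ does occur, but those examples have bounded injectivity radius. For $n\geq 5$ with $n\neq 7$ we know of no previous example of a closed hyperbolic $n$-manifold with $b_1=0$. The difficulty is that the standard arithmetic manifolds, those defined by quadratic forms, contain infinitely many immersed totally geodesic hypersurfaces. Millson \cite{Mil} used these hypersurfaces to show that $b_1>0$ in suitable congruence covers.

The same hypersurfaces give rise to deformations. Johnson and Millson \cite{JM} showed that the real projective structure of a closed hyperbolic manifold can be bent along an embedded two-sided totally geodesic hypersurface. Many closed hyperbolic $3$-manifolds are projectively rigid (see \cite{CLT} and \cite{HP}), and it is natural to ask whether rigid examples exist in all dimensions. Our manifolds answer this question as well.

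By a closed totally geodesic hypersurface of $\H^n/\Gamma$ we mean the quotient of a hyperplane by its full stabilizer in $\Gamma$, when this quotient is compact. It need not be embedded. It is {\em one-sided} if some element of the stabilizer exchanges the two half-spaces.

\begin{theorem}
\label{main}
Let $n\geq 4$ and $R>0$. There is a closed orientable arithmetic hyperbolic $n$-manifold $M=\H^n/\Gamma$, with injectivity radius at least $R$ at every point, such that:
\begin{enumerate}
\item every closed totally geodesic hypersurface of $M$ is one-sided;
\item $b_1(M)=0$, and if $n$ is odd then $b_j(M)=0$ for all odd $j<n/3$;
\item $H^1(\Gamma,\mathfrak{sl}(n+1,\R))=0$.
\end{enumerate}
For each $n$ and $R$, such manifolds occur in infinitely many commensurability classes.
\end{theorem}

\begin{corollary}
\label{rigid}
The groups $\Gamma$ of Theorem \ref{main} are locally rigid in $\SL(n+1,\R)$ and in $\mathrm{SU}(n,1)$. In particular, the real projective structure on $M$ defined by the hyperbolic metric has no non-trivial small deformations.
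\end{corollary}

The construction of $M$ and the proof of (1) use only classical number theory. Parts (2) and (3) are deduced from (1), and a version of it in higher codimension, by means of a theorem of Bergeron, Millson and Moeglin \cite{BMM} recalled in \S\ref{cycles}. That theorem rests on Arthur's endoscopic classification \cite{Art}, so (2), (3) and Corollary \ref{rigid} have the same dependence.

Our strategy has a parallel in the work of Chu and Reid \cite{CR1, CR2}, who ruled out closed embedded totally geodesic hypersurfaces in certain link complements in $S^4$. Their manifolds are congruence manifolds with a group of coordinate reflections as symmetries. In \cite{CR2} they use an arithmetic parametrization to reduce infinitely many totally geodesic surfaces to a short list, and then exhibit, for each entry of the list, a group element that makes the surface cross itself. Here we look for an element that exchanges the two sides. We enlarge a congruence subgroup by a group of coordinate sign changes, defined at a few primes. At these primes the hypersurfaces fall into finitely many cases, and each case is dealt with by one sign change. The main complication is to have enough sign changes for this while keeping $\Gamma$ torsion-free. This is easy when $n$ is odd, and most delicate when $n=4$.

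Two of the ingredients have appeared in related settings. Spinor norms were used to control orientations of geodesic cycles by Millson and Raghunathan \cite{MR}, and Long and Reid \cite{LR} built non-orientable manifolds by enlarging a congruence subgroup while avoiding torsion. See also \cite{JR} for one-sided totally geodesic surfaces in Bianchi orbifolds.

The groups $H_1(M,\Z)$ in our examples are finite of even order (see Remark \ref{final}), which leaves the following open.

\begin{quest}
For which $n\geq 4$ is there a closed hyperbolic $n$-manifold $M$ with $H_1(M,\Z)=0$?
\end{quest}

\section{Recap from \texorpdfstring{\cite{BMM}}{Bergeron, Millson and Moeglin}}
\label{recap}

\subsection{The quadratic forms}
\label{forms}
Fix $n\geq 4$ and an odd positive integer $m$. Let $k=\Q(\sqrt{m^2+1})\subset\R$, with ring of integers $\cO$ and non-trivial automorphism $\sigma$. Since $m^2+1\equiv 2 \pmod 4$, this is a real quadratic field in which $2$ ramifies. The element $\epsilon=m-\sqrt{m^2+1}$ is a unit with $\epsilon<0<\sigma(\epsilon)$. Let $V=k^{n+1}$, equipped with the form
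\[
f=\epsilon x_0^2+x_1^2+\cdots+x_n^2,
\]
and set $\langle x,y\rangle=f(x+y)-f(x)-f(y)$. On $V_\R=V\otimes_k\R$ the form $f$ has signature $(n,1)$, while its conjugate under $\sigma$ is positive definite. We take $\H^n$ to be one sheet of the hyperboloid $f=-1$ in $V_\R$, and write $\SO^+(n,1)$ for its group of orientation-preserving isometries. The word {\em prime} will mean a finite prime of $k$, and a subscript $\fp$ or $\fq$ denotes completion.

If $f(w)\neq 0$, the reflection in $w$ is
\[
\tau_w(x)=x-\frac{\langle x,w\rangle}{f(w)}\,w.
\]
The {\em spinor norm} is the homomorphism $\theta:\Or(V)\to k^*/(k^*)^2$ with $\theta(\tau_w)=f(w)$ (see \cite[\S 55]{OM}). It is defined in the same way for completions and for non-degenerate subspaces of $V$, and these definitions are compatible. An element of $\Or(V_\R)$ exchanges the two sheets of the hyperboloid exactly when its spinor norm is negative.

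By a {\em congruence subgroup} we mean a group
\[
\Gamma=\SO(V)\cap K\cap \SO^+(n,1),
\]
where $K$ is a compact open subgroup of the group of finite adelic points of $\SO(V)$. Since $f$ is anisotropic over $k$, such a group is a cocompact arithmetic lattice.

\subsection{Homology from totally geodesic submanifolds}
\label{cycles}
Let $\Gamma$ be a torsion-free congruence subgroup and $M=\H^n/\Gamma$. Call a $k$-subspace $X\subset V$ {\em positive} if $f$ is positive definite on $X_\R$. If $X$ is positive of dimension $j<n$, then $\H_X=\H^n\cap X_\R^\perp$ is totally geodesic of codimension $j$. Let $\Gamma_X$ be the subgroup of $\Gamma$ fixing $X$ pointwise. Then $C_X=\H_X/\Gamma_X$ is a closed orientable manifold immersed in $M$. After choosing an orientation, it defines a class $[C_X]\in H_{n-j}(M,\R)$.

Let $E$ be the space of self-adjoint endomorphisms of $V_\R$ of trace zero, on which $\Gamma$ acts by conjugation. This module is isomorphic to the space of harmonic polynomials of degree two on $V_\R$. Any $A\in E$ fixed by $\Gamma_X$ defines a class $[C_X\otimes A]\in H_{n-j}(M,E)$. The following is proved in \cite{BMM} (see \S 1 of that paper), where it is stated in the Poincar\'e dual form.

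\begin{theorem}[Bergeron--Millson--Moeglin]
\label{bmm}
Let $M$ be as above, with $n\geq 4$.
\begin{enumerate}
\item If $1\leq j<n/3$, then $H_{n-j}(M,\R)$ is spanned by the classes $[C_X]$ with $X$ positive of dimension $j$.
\item $H_{n-1}(M,E)$ is spanned by the classes $[C_X\otimes A]$ with $X$ a positive line and $A\in E$ fixed by $\Gamma_X$.
\end{enumerate}
\end{theorem}

It is enough to know these statements for some finite cover of $M$. Indeed, a finite covering is surjective on these homology groups, and it takes each class above to a multiple of a class of the same kind.

We say that $\gamma\in\Gamma$ {\em flips} $X$ if $\gamma x=-x$ for all $x\in X$.

\begin{lemma}
\label{flip}
Let $X$ be a positive subspace of odd dimension $j$ that is flipped by some $\gamma\in\Gamma$. Then $[C_X]=0$. If $j=1$, then also $[C_X\otimes A]=0$ for every $A\in E$ fixed by $\Gamma_X$.
\end{lemma}

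\begin{proof}
The element $\gamma$ normalizes $\Gamma_X$, and so induces an isometry of $C_X$ that commutes with the immersion into $M$. Now $\gamma$ preserves the orientation of $\H^n$ and acts by $-1$ on the normal space of $\H_X$, which has odd dimension. Hence this isometry reverses the orientation of $C_X$, and so
\[
[C_X]=-[C_X],\qquad [C_X\otimes A]=-[C_X\otimes \gamma A\gamma^{-1}].
\]
Suppose that $j=1$. Then $\Gamma_X$ is a lattice in $\SO^+(n-1,1)$, and by the Borel density theorem $A$ commutes with all of $\SO^+(n-1,1)$. Therefore $A$ is a scalar on $X_\R$ and a scalar on $X_\R^\perp$. Since $\gamma$ preserves both subspaces, $\gamma A\gamma^{-1}=A$.
\end{proof}

The groups we need are supplied by the next result.

\begin{prop}
\label{allflipped}
For every $R>0$ there is a torsion-free congruence subgroup $\Gamma$ such that $\H^n/\Gamma$ has injectivity radius at least $R$ at every point, and every positive line in $V$ is flipped by an element of $\Gamma$. If $n$ is odd, then so is every positive subspace of odd dimension less than $n/3$.
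\end{prop}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{rigid}]
Let $\Gamma$ be given by Proposition \ref{allflipped}. Suppose that the hyperplane orthogonal to $v\in V_\R$ covers a closed hypersurface. The stabilizer of $v$ in $\Gamma$ is then a lattice in $\SO^+(n-1,1)$, so by Borel density its space of fixed vectors is $\R v$. This space is defined by linear equations over $k$, and so $\R v=X_\R$ for a positive line $X\subset V$. An element flipping $X$ exchanges the two sides of the hyperplane, which proves (1).

Theorem \ref{bmm}, Lemma \ref{flip} and Poincar\'e duality give (2), and also show that $H^1(\Gamma,E)=0$. As $\Gamma$-modules,
\[
\mathfrak{sl}(n+1,\R)=\mathfrak{so}(n,1)\oplus E,\qquad \mathfrak{su}(n,1)=\mathfrak{so}(n,1)\oplus iE,
\]
and $H^1(\Gamma,\mathfrak{so}(n,1))=0$ by the Calabi--Weil rigidity theorem (see \cite[Chapter VII]{Rag}). Hence the first cohomology with coefficients in either Lie algebra vanishes. This proves (3), and the corollary follows from Weil's criterion for local rigidity \cite{Weil}.

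Finally, $k$ is an invariant of the commensurability class of $\Gamma$ \cite{Vin}. If $p\equiv 1\pmod 4$ is a rational prime, we can choose an odd $m$ for which $p$ divides $m^2+1$ exactly once, and then $p$ ramifies in $k$. Thus infinitely many fields $k$ occur.
\end{proof}

It remains to prove Proposition \ref{allflipped}. We define $\Gamma$ in \S\ref{groups} and find the flipping elements in \S\ref{flipping}.

\section{The congruence subgroups}
\label{groups}

\subsection{A lattice and some primes}
\label{primes}
Since $2$ ramifies in $k$, the Hamilton quaternion algebra over $k$ splits at every prime. Let $\mathcal M$ be a maximal order in this algebra. The reduced norm is a sum of four squares, so with $r=\lfloor n/4\rfloor$ we may regard
\[
L=\cO\perp \mathcal M^{r}\perp\cO^{\,n-4r}
\]
as an $\cO$-lattice in $V$, the first summand corresponding to $x_0$. Note that $f(L)\subset\cO$. For every prime $\fq$, the lattice $\mathcal M_\fq$ is isometric to $M_2(\cO_\fq)$ with the determinant form.

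We will use a set of primes $\Sigma=\{\fp_1,\ldots,\fp_s\}$, where
\[
s=1 \text{ if $n$ is odd},\qquad s=2\text{ if $n\geq 6$ is even},\qquad s=4\text{ if $n=4$}.
\]

\begin{lemma}
\label{chooseprimes}
We can choose distinct primes $\fp_1,\ldots,\fp_s$, all of arbitrarily large residue characteristic, so that each $\fp\in\Sigma$ has a totally positive generator $\pi_\fp$, and so that $-1$, $\epsilon$ and the elements $\pi_{\fp'}$ for $\fp'\in\Sigma\setminus\{\fp\}$ are squares in $k_\fp$.
\end{lemma}

\begin{proof}
Suppose that $\fp_1,\ldots,\fp_{i-1}$ have been chosen. By the Chebotarev density theorem, infinitely many primes split completely both in
\[
k(\sqrt{-1},\sqrt{\epsilon},\sqrt{\pi_{\fp_1}},\ldots,\sqrt{\pi_{\fp_{i-1}}})
\]
and in the narrow ray class field of modulus $\fp_1\cdots\fp_{i-1}$. Let $\fp_i$ be a new such prime of large residue characteristic. The first condition gives the required squares in $k_{\fp_i}$. The second gives a totally positive generator of $\fp_i$ that is congruent to $1$ modulo each earlier prime, and hence is a square there.
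\end{proof}

From now on we assume that the residue characteristic of each prime in $\Sigma$ exceeds $4(n+1)^2$.

\subsection{Layers and sign changes}
\label{layers}
Fix $\fp\in\Sigma$ and write $\pi=\pi_\fp$. A {\em frame} at $\fp$ is an orthogonal decomposition $V_\fp=H\perp Y\perp Z$ together with bases of the summands, as follows:
\begin{itemize}
\item $H$ is zero, or has a basis $u,u'$ with $f(u)=f(u')=0$ and $\langle u,u'\rangle=1$;
\item $Y$ has an orthogonal basis of vectors $e$ with $f(e)=\pi$;
\item $Z$ has an orthogonal basis of vectors $e$ with $f(e)=1$.
\end{itemize}
We call the non-zero summands the {\em layers} of the frame. Since $\epsilon$ is a square in $k_\fp$, the form $f$ is a sum of $n+1$ squares there. Since $-1$ is a square, the binary forms $x^2+y^2$, $xy$ and $\pi x^2+\pi y^2$ are equivalent. Hence frames exist with any prescribed dimensions, subject to $\dim H\in\{0,2\}$ and $\dim Y$ being even.

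A frame defines an ultrametric norm on $V_\fp$. We put $\|u\|=|\pi|^{1/4}$ and $\|u'\|=|\pi|^{-1/4}$, and $\|e\|=|f(e)|^{1/2}$ for the basis vectors of $Y$ and $Z$. We then set $\|\sum x_e e\|=\max |x_e|\,\|e\|$, where $e$ runs over the whole basis. This norm has the following properties.
\begin{enumerate}
\item[(N1)] $|\langle x,y\rangle|\leq\|x\|\,\|y\|$ for all $x,y$.
\item[(N2)] For $y\neq 0$ there is $y^*$ with $\langle y,y^*\rangle=1$ and $\|y^*\|=\|y\|^{-1}$.
\item[(N3)] A non-zero vector has a component in exactly one layer of the same norm as itself, and its other components have smaller norm. We call this its {\em leading layer}.
\end{enumerate}
For (N1) recall that $|2|=1$. For (N2), take a coordinate at which $\|y\|$ is attained, and let $y^*$ be a multiple of the basis vector that pairs non-trivially with that coordinate. For (N3), the norms of non-zero vectors in $H$, $Y$ and $Z$ lie in the disjoint sets $|\pi|^{\pm1/4+\Z}$, $|\pi|^{1/2+\Z}$ and $|\pi|^{\Z}$.

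Using the associated operator norm, let
\[
U_\fp=\{g\in\SO(V_\fp):\|g-1\|<1\}.
\]
This is a compact open pro-$p$ group, where $p$ is the residue characteristic. As $p$ is odd, every element of $U_\fp$ is a square, and so has trivial spinor norm.

A {\em sign change} is an element of $\SO(V_\fp)$ that is $\pm1$ on $H$ and multiplies each basis vector of $Y$ and $Z$ by $\pm 1$. The sign changes form an elementary abelian $2$-group $D_\fp$. They preserve the norm, so $D_\fp$ normalizes $U_\fp$, and $D_\fp\cap U_\fp=1$. We write
\[
\rho_\fp: U_\fp\rtimes D_\fp\to D_\fp
\]
for the projection. If $t^2=1$, we denote by $d(t)$ the dimension of the $(-1)$-eigenspace of $t$.

\begin{lemma}
\label{signs}
There are frames at the primes of $\Sigma$ and a subgroup $S<\prod_{\fp\in\Sigma}D_\fp$ with the following properties.
\begin{enumerate}
\item[(a)] Given one layer at each $\fp\in\Sigma$, there is $(t_\fp)\in S$ such that each $t_\fp$ acts as $-1$ on the given layer.
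\item[(b)] If $(t_\fp)\in S$ and $d(t_\fp)$ is independent of $\fp$, then its value is $0$ or $n+1$.
\end{enumerate}
If $n$ is odd we may take $S=\{\pm1\}$.
\end{lemma}

\begin{proof}
We treat the three values of $s$ in turn.

\medskip
\noindent{\bf $n$ odd:} Use a frame with the single layer $Z=V_{\fp_1}$. Since $\dim V$ is even, $-1$ is a sign change, and $S=\{\pm1\}$ satisfies (a) and (b).

\medskip
\noindent{\bf $n\geq 6$ even:} At $\fp_1$ and $\fp_2$ we use frames with $H=0$ and basis $e_0,\ldots,e_n$. At $\fp_1$, let $Y$ be spanned by $e_1,\ldots,e_n$ and $Z$ by $e_0$. At $\fp_2$, let $Y$ be spanned by $e_0,\ldots,e_3$ and $Z$ by $e_4,\ldots,e_n$. Define sign changes $y_i,z_i$ at $\fp_i$ as in the table below.

\begin{center}
\medskip
\begin{tabular}{|c|c|c|c|}
\hline
Prime&Element&Basis vectors negated&$d$\\
\hline
$\fp_1$&$y_1$&$e_1,\ldots,e_n$&$n$\\
$\fp_1$&$z_1$&$e_0,\ldots,e_{n-1}$&$n$\\
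$\fp_1$&$y_1z_1$&$e_0,e_n$&$2$\\
\hline
$\fp_2$&$y_2$&$e_0,\ldots,e_3$&$4$\\
$\fp_2$&$z_2$&$e_3,\ldots,e_n$&$n-2$\\
$\fp_2$&$y_2z_2$&all except $e_3$&$n$\\
\hline
\end{tabular}
\medskip
\end{center}

\noindent The set
\[
S'=\bigl(\{1,y_1z_1\}\times\{1,y_2z_2\}\bigr)\cup\bigl(\{y_1,z_1\}\times\{y_2,z_2\}\bigr)
\]
is a group of order $8$. Since $y_i=-1$ on $Y$ and $z_i=-1$ on $Z$, it satisfies (a). The pairs of values of $d$ on $S'$ are
\[
(0,0),\quad (0,n),\quad (2,0),\quad (2,n),\quad (n,4),\quad (n,n-2).
\]
For $n\geq 6$ only the first has equal entries, and we take $S=S'$.

\medskip
\noindent{\bf $n=4$:} At $\fp_1$ and $\fp_2$ we use the same frames and the same group $S'$. The pairs with equal entries are now $(0,0)$ and $(4,4)$, and we use $\fp_3$ and $\fp_4$ to exclude the second. At each of these primes take a frame with $\dim H=2$, with $Y$ spanned by $e_1,e_2$, and with $Z$ spanned by $e_0$. Let $h$ be the sign change negating $H$, let $y$ negate $e_1,e_2$, and let $z$ negate $e_0,e_1$. Then $d=2$ for $h$, $y$, $z$ and $yz$, and $d=4$ for $hy$, $hz$ and $hyz$.

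Let $S''<D_{\fp_3}\times D_{\fp_4}$ be generated by $(hy,z)$, $(hz,y)$ and $(y,hy)$. Its elements are
\[
\begin{gathered}
(1,1),\quad (yz,yz),\quad (hy,z),\quad (hz,y),\\
(y,hy),\quad (z,hz),\quad (h,hyz),\quad (hyz,h).
\end{gathered}
\]
The only pairs of values of $d$ with equal entries are $(0,0)$ and $(2,2)$. For each choice of a layer at $\fp_3$ (the row) and a layer at $\fp_4$ (the column), the next table gives an element of $S''$ acting as $-1$ on both.

\begin{center}
\medskip
\begin{tabular}{|c|c|c|c|}
\hline
&$H$&$Y$&$Z$\\
\hline
$H$&$(h,hyz)$&$(hz,y)$&$(hy,z)$\\
\hline
$Y$&$(y,hy)$&$(y,hy)$&$(hy,z)$\\
\hline
$Z$&$(z,hz)$&$(hz,y)$&$(z,hz)$\\
\hline
\end{tabular}
\medskip
\end{center}

\noindent Hence $S=S'\times S''$ satisfies (a). A value of $d$ common to all four primes lies in $\{0,4\}\cap\{0,2\}$, which gives (b).
\end{proof}

\subsection{The group $\Gamma$}
\label{gamma}
Fix frames and a group $S$ as in Lemma \ref{signs}. Let $K$ consist of the families $(g_\fq)$, indexed by all primes, such that
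\begin{itemize}
\item $g_\fq\in\SO(L_\fq)$ for $\fq\notin\Sigma$;
\item $g_\fp\in U_\fp\rtimes D_\fp$ for $\fp\in\Sigma$, and $(\rho_\fp(g_\fp))_{\fp\in\Sigma}\in S$.
\end{itemize}
This is a compact open subgroup of the finite adelic points of $\SO(V)$. We let $\Gamma=\SO(V)\cap K\cap\SO^+(n,1)$.

\begin{lemma}
\label{torsionfree}
The group $\Gamma$ is torsion-free. The translation length $\ell$ of any non-trivial element satisfies
\begin{equation}
\label{length}
N(\fp_1)\leq 4(n+1)(\cosh 2\ell+n).
\end{equation}
\end{lemma}

\begin{proof}
Let $\gamma\in\Gamma$ and put $t_\fp=\rho_\fp(\gamma)$ for $\fp\in\Sigma$. Since $\gamma$ lies in a compact group at every prime, $\tr\,\gamma$ and $\tr\,\gamma^2$ belong to $\cO$. We have $\|\gamma-t_\fp\|<1$ and $\|\gamma^2-1\|<1$, and the absolute value of a trace is at most the operator norm. Therefore
\begin{equation}
\label{traces}
\tr\,\gamma\equiv n+1-2d(t_\fp),\qquad \tr\,\gamma^2\equiv n+1\pmod{\fp}.
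\end{equation}

Suppose first that $\gamma^2=1$, so that $\tr\,\gamma=n+1-2d(\gamma)$. The residue characteristics exceed $n+1$, and so \eqref{traces} gives $d(t_\fp)=d(\gamma)$ for all $\fp\in\Sigma$. By Lemma \ref{signs}(b), $\gamma=\pm1$. As $-1$ exchanges the sheets of the hyperboloid, $\gamma=1$.

Now suppose that $\gamma^2\neq1$, and let $\ell\geq 0$ be the translation length of $\gamma$. By \eqref{traces}, the element $\beta=\tr\,\gamma^2-(n+1)$ lies in $\fp_1$. The matrix $\sigma(\gamma^2)$ is a non-trivial element of a compact orthogonal group, so $0<|\sigma(\beta)|\leq 2(n+1)$. The eigenvalues of $\gamma^2$ are $e^{\pm2\ell}$ together with $n-1$ numbers of modulus one, so $|\beta|\leq 2\cosh 2\ell+2n$. Since $N(\fp_1)\leq|\beta\,\sigma(\beta)|$, we obtain \eqref{length}. As $N(\fp_1)>4(n+1)^2$, this forces $\ell>0$, and so $\gamma$ has infinite order.
\end{proof}

By \eqref{length}, taking $N(\fp_1)$ large makes the injectivity radius of $\H^n/\Gamma$ at least $R$ everywhere.

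\section{Proving that every hypersurface is one-sided}
\label{flipping}

Throughout this section $X\subset V$ is a positive subspace of dimension $j$, where either $j=1$, or both $n$ and $j$ are odd and $j<n/3$. To finish the proof of Proposition \ref{allflipped} we must find $\gamma\in\Gamma$ flipping $X$. We first do this at each prime, keeping track of spinor norms.

\subsection{The primes outside $\Sigma$}

\begin{lemma}
\label{goodprimes}
Let $\fq$ be a prime and $c\in\cO_\fq^*$. There is $\delta_\fq\in\Or(L_\fq)$ that fixes $X$ pointwise, with $\det\delta_\fq=(-1)^{n+1}$ and $\theta(\delta_\fq)=c$.
\end{lemma}

\begin{proof}
By a {\em plane} we mean a copy of $\cO_\fq^2$ with the form $xy$. The lattice $M_2(\cO_\fq)$ is the orthogonal sum of two planes, namely the diagonal and the antidiagonal matrices. Any matrix in $M_2(k_\fq)$ can be made diagonal by multiplying on the left and right by elements of $\SL(2,\cO_\fq)$, and these operations are isometries of $M_2(\cO_\fq)$. Thus, given a vector $x\in V_\fq$, any orthogonal sum of two planes in $L_\fq$ can be decomposed again as an orthogonal sum of two planes, one of which is orthogonal to $x$. Repeating this, an orthogonal sum of $i$ planes contains an orthogonal sum of $i-1$ planes that is orthogonal to $x$.

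Now $L_\fq$ contains an orthogonal sum of $2r$ planes. Since $j$ is odd and $n\geq 3j+1\geq 2j+2$, we have $2r=2\lfloor n/4\rfloor\geq j+1$. Applying the previous paragraph to the vectors of a basis of $X$ in turn, we find a plane in $L_\fq$ orthogonal to $X$. It contains vectors $w,w'$ with $f(w)=c$ and $f(w')=1$. These values are units and $\langle L_\fq,L_\fq\rangle\subset\cO_\fq$, so $\tau_w$ and $\tau_{w'}$ preserve $L_\fq$. Take $\delta_\fq=\tau_w$ if $n$ is even, and $\delta_\fq=\tau_w\tau_{w'}$ if $n$ is odd.
\end{proof}

\subsection{The primes in $\Sigma$}
The next lemma is a form of Witt's theorem, proved with the Cayley transform.

\begin{lemma}
\label{cayley}
Let $\fp\in\Sigma$, and let $x,x'\in V_\fp$ satisfy $f(x)=f(x')$ and $\|x'-x\|<\|x\|$. Then $gx=x'$ for some $g\in U_\fp$.
\end{lemma}

\begin{proof}
Put $y=x+x'$ and $z=x'-x$. Then $\langle y,z\rangle=0$ and $\|z\|<\|x\|=\|y\|$. Take $y^*$ as in (N2), and define
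\[
B(w)=\langle w,y^*\rangle z-\langle w,z\rangle y^*.
\]
The operator $B$ is skew-adjoint, and $\|B\|\leq\|z\|/\|y\|<1$ by (N1). Hence $g=(1-B)^{-1}(1+B)$ is an isometry with $\|g-1\|<1$. Its determinant is $\pm1$ and is congruent to $1$ modulo $\fp$, so $g\in U_\fp$. Finally, the equation $By=z$ can be rewritten as $(1+B)x=(1-B)x'$.
\end{proof}

\begin{lemma}
\label{specialprimes}
There are elements $g_\fp\in U_\fp\rtimes D_\fp$ for $\fp\in\Sigma$, with $(\rho_\fp(g_\fp))\in S$, such that each $g_\fp$ acts as $-1$ on $X$ and $\theta(-g_\fp)=\pi_\fp^{a_\fp}$ for some $a_\fp\in\{0,1\}$.
\end{lemma}

\begin{proof}
If $n$ is odd, take $g_{\fp_1}=-1$ and $a_{\fp_1}=0$. If $n$ is even, then $X=kv$ is a line. By Lemma \ref{signs}(a) there is $(t_\fp)\in S$ such that each $t_\fp$ acts as $-1$ on the leading layer of $v$ at $\fp$. By (N3) we have $\|t_\fp v+v\|<\|v\|$. Lemma \ref{cayley} therefore gives an element of $U_\fp$ taking $t_\fp v$ to $-v$. Let $g_\fp$ be the product of this element with $t_\fp$, so that $g_\fp v=-v$ and $\rho_\fp(g_\fp)=t_\fp$.

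Since $\theta$ is trivial on $U_\fp$, we have $\theta(-g_\fp)=\theta(-t_\fp)$. Now $-t_\fp$ is a product of reflections in basis vectors of $Y$ and $Z$, possibly together with $\tau_{u+u'}\tau_{u-u'}$, which is $-1$ on $H$. These reflections have spinor norms $\pi_\fp$, $1$ or $-1$, and $-1$ is a square in $k_\fp$.
\end{proof}

\subsection{Completing the proof}
We use the strong approximation theorem for rotations \cite[104:4]{OM} in the following form.

\begin{theorem}
\label{strong}
Let $W$ be a non-degenerate quadratic space over $k$ of dimension at least $3$ that is indefinite at some real place, and let $\Lambda\subset W$ be a lattice. Let $T$ be a finite set of primes, and for $\fq\in T$ let $\eta_\fq\in\SO(W_\fq)$ have trivial spinor norm. Then there is $\eta\in\SO(W)$ with trivial spinor norm that is arbitrarily close to $\eta_\fq$ for $\fq\in T$ and preserves $\Lambda_\fq$ for $\fq\notin T$.
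\end{theorem}

\begin{proof}[Proof of Proposition \ref{allflipped}]
By Lemma \ref{torsionfree} it remains only to flip $X$. Let $W=X^\perp$. This space has dimension at least $4$, is indefinite at the identity embedding of $k$, and is positive definite at $\sigma$. We identify $\Or(W)$ with the subgroup of $\Or(V)$ fixing $X$ pointwise, and similarly for the completions.

Take $g_\fp$ and $a_\fp$ from Lemma \ref{specialprimes}, and put
\[
c=\epsilon\prod_{\fp\in\Sigma}\pi_\fp^{a_\fp}.
\]
Then $c<0<\sigma(c)$, and $c$ is a unit at every prime outside $\Sigma$. By Lemma \ref{chooseprimes}, $c$ agrees with $\pi_\fp^{a_\fp}$ modulo squares in $k_\fp$ for each $\fp\in\Sigma$. Set $\delta_\fp=-g_\fp$ for $\fp\in\Sigma$, and let $\delta_\fq$ be given by Lemma \ref{goodprimes} for $\fq\notin\Sigma$. At every prime we now have an element of $\Or(W_\fq)$ with determinant $(-1)^{n+1}$ and spinor norm $c$.

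There is also a global element with these invariants. Indeed, the forms $f|_W-c\,x^2$ and $f|_W-x^2$ have at least five variables and are indefinite at both real places. By the Hasse--Minkowski theorem they are isotropic, and so there are $w,w'\in W$ with $f(w)=c$ and $f(w')=1$. Let $\delta_0=\tau_w$ if $n$ is even, and $\delta_0=\tau_w\tau_{w'}$ if $n$ is odd.

Choose a finite set of primes $T\supset\Sigma$ such that, for $\fq\notin T$, the element $\delta_0$ preserves $L_\fq$ and
\[
L_\fq=(L\cap X)_\fq\oplus(L\cap W)_\fq.
\]
For $\fq\in T$ the element $\eta_\fq=\delta_0^{-1}\delta_\fq$ lies in $\SO(W_\fq)$ and has trivial spinor norm. Apply Theorem \ref{strong} with $\Lambda=L\cap W$ to obtain $\eta\in\SO(W)$, and set
\[
\gamma=-\delta_0\eta.
\]
Then $\gamma$ acts as $-1$ on $X$, and $\det\gamma=1$. We check that $\gamma\in\Gamma$.

For $\fq\notin T$, both $\delta_0$ and $\eta$ preserve $L_\fq$, and hence so does $\gamma$. For $\fq\in T$, the element $\gamma$ is as close as we wish to $-\delta_\fq$. We may therefore arrange that $\gamma\in\SO(L_\fq)$ for $\fq\in T\setminus\Sigma$, and that $\gamma\in g_\fp U_\fp$ for $\fp\in\Sigma$. Thus $\gamma\in K$. Finally, $\delta_0\eta$ has spinor norm $c<0$, so it exchanges the two sheets of the hyperboloid. Since $-1$ also exchanges them, $\gamma\in\SO^+(n,1)$.
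\end{proof}

\begin{rem}
\label{final}
No element of $U_\fp$ sends a non-zero vector to its negative. Hence every flipping element has non-trivial image under the homomorphism $\Gamma\to S$, and the finite group $H_1(M,\Z)$ has even order. We also note that the method says nothing about conformal rigidity. The relevant module in that case is $V_\R$, and an element flipping the line $kv$ changes the sign of both the orientation of $C_{kv}$ and the coefficient $v$, so the argument of Lemma \ref{flip} does not apply.
\end{rem}

\end{document}
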